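\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\newtheorem*{CorE}{Corollary E}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{setup}[thm]{Setup}

\renewcommand{\bar}{\overline}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Topological rigidity of Bowditch boundaries]{Regular curves and topological rigidity of boundaries of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

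\begin{abstract}
A regular curve is a continuum whose points can be separated from one another by finite sets. We prove that if no two points disconnect a regular curve, then the group of all its homeomorphisms is a locally compact convergence group. Every finitely presented discrete subgroup without a finite orbit is relatively hyperbolic, and its limit set is its Bowditch boundary.

For Bowditch boundaries that are regular curves we obtain a topological form of Mostow rigidity, with no restriction on the peripheral subgroups. It holds exactly when there are no cut points and all cut pairs are parabolic. Finally, we show that every finitely generated group with infinitely many ends and no nontrivial finite normal subgroup is the full homeomorphism group of one of its Bowditch boundaries.
\end{abstract}

\subjclass[2020]{20F67, 20E08, 54F50}
\maketitle

\section{Introduction}

Finite subsets that disconnect the boundary of a group are closely tied to its splittings. For a one-ended hyperbolic group, Bowditch \cite{Bo98} reads the JSJ decomposition from the cut pairs of the Gromov boundary. For a relatively hyperbolic pair $(G,\P)$ with connected boundary $\partial(G,\P)$, every cut point is parabolic \cite{DH}, and conical local cut points lead to splittings over two-ended groups \cite{Ha}. Hruska--Walsh \cite{HW} found that a cut pair may also consist of two parabolic points and be inseparable. Srivastava \cite{Sr} shows that such pairs come from splittings over finite groups, and describes the boundary as a tree of smaller boundaries.

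That description is motivated by a question of Kapovich--Kleiner \cite{KK}: which spaces are boundaries? Its companion asks which groups have a given boundary $M$. Since all these groups act on $M$, the answer depends on the size of $\Homeo(M)$. Kapovich--Kleiner call $G$ \emph{topologically rigid} if every homeomorphism of its boundary comes from $G$. They construct such hyperbolic groups with two-dimensional boundary, and prove that there are none with one-dimensional boundary.

With parabolic points, rigidity in dimension one is known in two settings. Cashen--Macura \cite{CM} prove a rigidity theorem for free groups with cyclic peripheral subgroups, when the boundary has no cut pairs. Ha\"issinsky--Luo \cite{HL}, extending results on gaskets such as \cite{LLMM}, determine the geometrically finite Kleinian groups that have finite index in the homeomorphism group of their limit set. Both results start from a special kind of group and use its geometry.

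We show that for a classical family of continua, rigidity follows from the topology alone. A \emph{regular curve} is a nondegenerate continuum with a basis of open sets whose frontiers are finite. Every nondegenerate connected Bowditch boundary of a virtually free group is a regular curve (Example~\ref{vfree}). We call a continuum \emph{$3$--connected} if no set of at most two points disconnects it. The Apollonian gasket is a $3$--connected regular curve.

\begin{ThmA}[Convergence from topology]
Let $M$ be a $3$--connected regular curve. Every sequence of homeomorphisms of $M$ has a subsequence that either converges uniformly to a homeomorphism, or converges to a constant locally uniformly off a single point. Moreover, $\Homeo(M)$ is locally compact and totally disconnected.
\end{ThmA}

No group action, self-similarity or planarity is assumed. The circle and the Menger curve show that neither hypothesis can be dropped. For Bowditch boundaries we can say precisely which cut pairs are compatible with rigidity: they are the parabolic ones.

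\begin{ThmB}[Rigidity and parabolic cut pairs]
Let $(G,\P)$ be a relatively hyperbolic pair, with $G$ finitely generated, whose boundary $M$ is a regular curve. The following are equivalent.
\begin{enumerate}
\item $M$ has no cut point, and both points of every cut pair are parabolic.
\item $\Homeo(M)$ satisfies the conclusions of Theorem~A, and $G$ maps with finite kernel onto a uniform lattice in $\Homeo(M)$.
\item $\Homeo(M)$ is locally compact.
\end{enumerate}
\end{ThmB}

For such $M$, the groups with boundary $M$ are therefore the uniform lattices of $\Homeo(M)$, up to finite kernels (Corollary~\ref{lattices}). Theorem~B and the theorem of Ha\"issinsky--Luo overlap, but neither contains the other, since theirs is not confined to regular curves.

The next theorem shows that relative hyperbolicity need not be assumed either.

\begin{ThmC}[Geometric finiteness]
Let $M$ be a $3$--connected regular curve, and let $G$ be a finitely generated discrete subgroup of $\Homeo(M)$ with no finite orbit. Then $G$ has infinitely many ends. If $G$ is finitely presented, then it is relatively hyperbolic and its limit set is equivariantly homeomorphic to its Bowditch boundary.
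\end{ThmC}

Thus if a finitely presented discrete group acts minimally on $M$, then $M$ is a Bowditch boundary and the group is cocompact in $\Homeo(M)$. Our last theorem identifies the finitely generated groups that can be all of $\Homeo(M)$.

\begin{ThmD}[Realization]
For a finitely generated group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ has infinitely many ends and no nontrivial finite normal subgroup.
\item There is a family $\P$ such that $(G,\P)$ is relatively hyperbolic, $\partial(G,\P)$ is a $3$--connected regular curve, and $G\to\Homeo(\partial(G,\P))$ is an isomorphism.
\item $G$ is the full homeomorphism group of a $3$--connected regular curve on which it acts minimally.
\end{enumerate}
\end{ThmD}

So nonabelian free groups, the modular group, and $Q*\Z$ for every nontrivial finitely generated $Q$ are topologically rigid for a suitable peripheral structure. There are only countably many Gromov boundaries of hyperbolic groups. The relative situation is very different.

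\begin{CorE}
There are continuum many pairwise non-homeomorphic one-dimensional Bowditch boundaries, all connected and without cut points or cut pairs.
\end{CorE}

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains background. In Section~\ref{sec:degen} we study limits of graphs of homeomorphisms and prove Theorem~A. The main point is that when a sequence blows up a point to a continuum, each end at that point can attach to the continuum in only one place, and this produces a cut pair.

In Section~\ref{sec:pairs} we show that such a cut pair cannot occur when all cut pairs are parabolic, and we deduce Theorem~B.

Section~\ref{sec:pinch} studies quotients of boundaries of trees and proves Theorem~C, using Bowditch's theorem on Cantor sets \cite{Bo02}. Section~\ref{sec:realize} proves Theorem~D by pinching the boundary of a tree twice. The first pinching makes the homeomorphism group locally compact, and the second reduces it to $G$.

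\section{Preliminaries}\label{sec:prelim}

Here we fix terminology and state the results that we use from the literature.

\subsection{Convergence actions and relatively hyperbolic groups}
Let $M$ be a compact metric space with at least three points, and give $\Homeo(M)$ the uniform topology. A sequence $(f_n)$ \emph{collapses}, with repelling point $r$ and attracting point $a$, if $f_n\to a$ locally uniformly on $M\sm\{r\}$. The inverses then collapse with $a$ and $r$ exchanged. We say $\Homeo(M)$ has the \emph{convergence property} if every sequence has a convergent or a collapsing subsequence. This implies local compactness, since a sequence that moves three given points very little cannot collapse.

An action of a discrete group is a \emph{convergence action} if every sequence of distinct elements has a collapsing subsequence. It is \emph{non-elementary} if it has no finite orbit. We use the following facts about non-elementary convergence actions \cite{Tu94,Bo99}.
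\begin{itemize}
\item The limit set is perfect and lies in every nonempty closed invariant set.
\item If $(g_n)$ collapses with $a\ne r$, then $g_n$ is eventually loxodromic, and its fixed points satisfy $g_n^+\to a$ and $g_n^-\to r$.
\item Loxodromic elements that share one fixed point share both.
\item If the action is minimal, the pairs $(g^+,g^-)$ are dense in $M\times M$. Hence any proper closed set can be moved into any nonempty open set.
\end{itemize}

A point $x$ is \emph{conical} if some sequence $(g_n)$ collapses with repelling point $x$ and attracting point $b$, while $g_nx\to a\neq b$. Loxodromic fixed points are conical. We call $x$ \emph{parabolic} if its stabilizer is infinite and acts properly discontinuously and cocompactly on $M\sm\{x\}$. An action is \emph{expansive} if there is $\epsilon>0$ such that every pair of distinct points has a translate of diameter at least $\epsilon$.

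\begin{thm}[\cite{Tu98,Ya,Ge}; see also \cite{Hr,Os}]\label{gy}
Suppose a finitely generated group $G$ has a minimal non-elementary convergence action on $M$. Then $M$ is equivariantly homeomorphic to a Bowditch boundary $\partial(G,\P)$ if and only if the action is expansive. In that case each point is conical or parabolic, and not both. There are countably many parabolic points, and their stabilizers, which form $\P$, are finitely generated.
\end{thm}

We allow $\P$ to be empty.

\subsection{Peano continua and regular curves}
We write $\Fr X$ for the frontier of $X$. A regular curve $M$ is locally connected \cite[Chapter~V]{Wh42}, so it is a Peano continuum. It also has the following property.
\begin{equation}\label{bound}
\parbox{0.82\textwidth}{For each $\delta>0$, there is a bound on the number of pairwise disjoint connected subsets of $M$ of diameter at least $\delta$.}
\end{equation}
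Indeed, cover $M$ by finitely many open sets of diameter less than $\delta$ with finite frontiers. Each of the connected sets meets one of these frontiers.

Let $M$ be a Peano continuum without cut points. If $\{x,y\}$ is a cut pair, then every component of $M\sm\{x,y\}$ accumulates at both $x$ and $y$. Given $x$, choose connected open neighborhoods $U_j$ shrinking to $x$, with $\bar U_{j+1}\subset U_j$. Each $U_j\sm\{x\}$ has finitely many components. An \emph{end at $x$} is an end of the space $M\sm\{x\}$, that is, a nested sequence $(A_j)$ of components of the sets $U_j\sm\{x\}$. The point $x$ is a \emph{local cut point} if there is more than one end at $x$. Every point of a minimal finite separating set is a local cut point.

We need two theorems of Whyburn. First, a continuum with uncountably many local cut points has a point with arbitrarily small neighborhoods whose frontiers have two points \cite{Wh33}. Thus \emph{a $3$--connected Peano continuum has only countably many local cut points}. Second, in a connected, locally connected, locally compact separable metric space without cut points, any two points lie on a simple closed curve \cite{Wh31}.

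Fix a nonprincipal ultrafilter on the natural numbers. The phrase \emph{almost all} and the symbol $\lim$ refer to it. For subsets $X_n\subset M$, let $\lim X_n$ be the set of points $\lim x_n$ with $x_n\in X_n$ for almost all $n$. This set is closed, and it is connected if the $X_n$ are. A compact set that misses $\lim X_n$ misses almost all $X_n$.

\begin{lem}\label{limits}
Let $M$ be a Peano continuum.
\begin{enumerate}
\item For any sets $X_n\subset M$ we have
\[\Fr(\lim X_n)\subset \lim X_n\cap\lim(M\sm X_n)\subset\lim\Fr X_n.\]
\item Suppose $k$ is the least size of a finite separating set. If the $S_n$ are separating sets of size $k$ and $S=\lim S_n$ is not a single point, then $S$ is a separating set of size $k$.
\end{enumerate}
\end{lem}
\begin{proof}
The closed sets $\lim X_n$ and $\lim(M\sm X_n)$ cover $M$, which gives the first inclusion. A connected neighborhood of a point lying in both meets $\Fr X_n$ for almost all $n$, which gives the second.

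For (2), let $X_n$ and $X_n'$ be distinct components of $M\sm S_n$. Both have frontier $S_n$. Their limits are continua containing $S$, so they are infinite. By (1), the sets $\lim X_n$ and $\lim(M\sm X_n)$ partition $M\sm S$ into nonempty relatively closed sets. Finally $|S|\le k$, so $|S|=k$.
\end{proof}

The second part of the next lemma is essentially contained in \cite{Bo98,Ha}. We include a short proof.

\begin{lem}\label{ends}
Let $M=\partial(G,\P)$ be a Peano continuum without cut points.
\begin{enumerate}
\item The space of ends at a parabolic point is homeomorphic to the space of ends of its stabilizer.
\item If some conical point is a local cut point, then the fixed points of some loxodromic element form a cut pair.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the classical theorem of Hopf and Freudenthal, applied to the proper cocompact action on the complement of the point.

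For (2), let $x$, $g_n$, $a$ and $b$ be as in the definition of a conical point. Let $A$ and $A'$ be distinct components of some $U_j\sm\{x\}$. Each accumulates at $x$ and on $\Fr U_j$. So $\lim g_nA$ and $\lim g_nA'$ are continua containing $a$ and $b$, and $\lim\Fr g_nA=\{a,b\}$. By Lemma~\ref{limits}, the set $Y=(\lim g_nA)\sm\{a,b\}$ is a nonempty proper clopen subset of $M\sm\{a,b\}$.

Choose disjoint open neighborhoods $N_a$ and $N_b$ of $a$ and $b$ such that $E=M\sm(N_a\cup N_b)$ meets both $Y$ and its complement. For almost all $n$,
\[g_nA\cap E=Y\cap E,\qquad g_nx\in N_a,\qquad g_n(\Fr A\sm\{x\})\subset N_b.\]
Fix one such $n$, and take another such index $m$ so large that $h=g_mg_n^{-1}$ is loxodromic, with $h^-\in N_a$, $h^+\in N_b$ and $h(M\sm N_a)\subset N_b$.

Put $\Omega=M\sm(N_b\cup h^{-1}N_a)$. The sets $h^i\Omega$, for $i\in\Z$, form a locally finite closed cover of $M\sm\{h^\pm\}$. Only consecutive ones meet, and $\Omega\cap h\Omega=E$. The set $W=g_nA\cap\Omega$ is clopen in $\Omega$, and $W\cap E=hW\cap E=Y\cap E$. Hence $\bigcup_i h^iW$ is a nonempty proper clopen subset of $M\sm\{h^\pm\}$.
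\end{proof}

\subsection{Boundaries of trees}
Let $G$ be finitely generated. By a \emph{$G$--tree} we mean a simplicial tree $T$, other than a point or a line, on which $G$ acts minimally, without inversions and with finite edge stabilizers. The quotient is then finite, and the vertex stabilizers $G_v$ are finitely generated.

Let $Z(T)$ be the set of ends of $T$ together with the vertices of infinite valence. Each edge divides $Z(T)$ into two \emph{halves}. The halves generate a topology in which $Z(T)$ is a Cantor set. It is the Bowditch boundary of $G$ relative to the infinite vertex stabilizers \cite{Bo02,Bo12}.

\begin{thm}[Bowditch \cite{Bo02}]\label{cantor}
If a finitely presented group $G$ has a minimal convergence action on a Cantor set $Z$, then $Z$ is equivariantly homeomorphic to $Z(T)$ for some $G$--tree $T$.
\end{thm}

\section{Degenerating homeomorphisms of a regular curve}\label{sec:degen}

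In this section we describe how the convergence property can fail (Proposition~\ref{degen}), and we deduce Theorem~A.

\begin{setup}\label{relation}
Let $M$ be a regular curve without cut points, and let $(f_n)$ be a sequence in $\Homeo(M)$. Let $R\subset M\times M$ be the limit of the graphs of the $f_n$. We regard this closed set as a relation, so that
\[R(x)=\{\lim f_nx_n\mid \lim x_n=x\}=\bigcap_j\lim f_n(U_j),\]
where the $U_j$ are connected neighborhoods shrinking to $x$. Thus $R(x)$ is a nonempty continuum, and it follows that $R(X)$ is connected whenever $X$ is. The inverse sequence gives the inverse relation.
\end{setup}

If all fibers of $R$ and $R^{-1}$ are points, then $R$ is the graph of a homeomorphism and a subsequence of $(f_n)$ converges to it. If $R(M\sm\{x\})$ is a point for some $x$, then a subsequence collapses.

\begin{prop}\label{degen}
In Setup~\ref{relation}, suppose no subsequence of $(f_n)$ converges or collapses. After possibly replacing each $f_n$ by its inverse, there are a point $x$, an end $e$ at $x$, and distinct points $u,v$ with the following properties.
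\begin{enumerate}
\item $\lim f_nx=u$, and the sets $R(z)$ converge to $v$ as $z$ tends to $e$.
\item There is a set $I$ in the ultrafilter such that $\{f_nx,v\}$ is a cut pair for $n\in I$. If $m,n\in I$ and $f_mx\ne f_nx$, then $\{f_mx,f_nx\}$ is a cut pair.
\item The end $e$ is isolated in the space of ends at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
After inverting if necessary, some $R(x)$ is not a point. Put $u=\lim f_nx$. Choose $y\in R(x)\sm\{u\}$ and points $x_n$ with $\lim x_n=x$ and $\lim f_nx_n=y$. For each $j$, almost all $x_n$ lie in one component $A_j$ of $U_j\sm\{x\}$. These components define an end $e$ at $x$.

\emph{Step 1: the sets $R(A_j)$ shrink to a point.}
They are nested, so suppose they all have diameter greater than some $\delta>0$. Choose $z,z'\in A_j$ such that $R(z)$ and $R(z')$ contain points more than $\delta$ apart. Let $L_j$ be a connected open set containing $z$ and $z'$, with $\bar L_j\subset A_j$. Then $\diam f_n(L_j)>\delta$ for almost all $n$.

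Since $x\notin\bar L_j$, infinitely many of the $L_j$ are pairwise disjoint. Any finite number of these are carried by a single $f_n$ to disjoint connected sets of diameter greater than $\delta$. This contradicts \eqref{bound}. Let $v$ be the point to which the $R(A_j)$ shrink. Then (1) holds.

\emph{Step 2: $\{u,v\}$ is a cut pair.}
Put $Y_j=\lim f_n(A_j)$ and $Y=\bigcap_jY_j$. Then $Y$ is a continuum containing $u$ and $y$, so it is infinite. Since $\Fr A_j\sm\{x\}$ is a compact subset of $A_{j-1}$, we have
\[\lim\Fr f_n(A_j)\subset\{u\}\cup R(A_{j-1}).\]
Let $z\in Y\sm\{u,v\}$, and let $O$ be a connected neighborhood of $z$ whose closure misses $u$ and $v$. For large $j$, Lemma~\ref{limits} shows that the closed sets $Y_j$ and $\lim f_n(M\sm A_j)$ partition $O$. So $O$ lies in the first and misses the second.

This has three consequences. First, $Y\sm\{u,v\}$ is open. Second, $R^{-1}(z)=\{x\}$ for every $z\in Y\sm\{u,v\}$. Third, if $E\subset M\sm\{u,v\}$ is compact, then for each sufficiently large $j$,
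\begin{equation}\label{agree}
f_n(A_j)\cap E=Y\cap E\quad\text{for almost all }n.
\end{equation}
Indeed, for large $j$ the compact set $E\cap Y$ misses $\lim f_n(M\sm A_j)$, and the compact set $E\sm Y$ misses $Y_j$.

If $Y=M$, the second consequence gives $R(M\sm\{x\})\subset\{u,v\}$. This set is connected, so it is a point and a subsequence collapses. Hence $Y\neq M$, and $Y\sm\{u,v\}$ is a nonempty proper clopen subset of $M\sm\{u,v\}$. As $M$ has no cut points, $u\ne v$.

\emph{Step 3: moving the cut from $u$ to $f_nx$.}
Choose open neighborhoods $N,N'$ of $u$ with $\bar N\subset N'$ and $v\notin\bar{N'}$, and put $E=\bar{N'}\sm N$. For each large $j$, the following hold for almost all $n$: the equality in \eqref{agree} holds, $f_nx\in N$, and $f_nx$ is the only point of $\Fr f_n(A_j)$ in $\bar{N'}$. Fix a large $j$, and let $I$ be the set of these $n$. For $n\in I$ define
\[W_n=\bigl(f_n(A_j)\cap N'\bigr)\cup(Y\sm N).\]
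This set agrees with $f_n(A_j)$ on $N'$ and with $Y$ outside $N$. Therefore $\Fr W_n\subset\{f_nx,v\}$. Both $W_n$ and its complement accumulate at $v$, so $\{f_nx,v\}$ is a cut pair. In particular both sets also accumulate at $f_nx$.

If $m\in I$ and $f_mx\ne f_nx$, then $f_nx\notin\Fr W_m$. So the symmetric difference of $W_m$ and $W_n$ is an infinite subset of $N$, with frontier contained in $\{f_mx,f_nx\}$. This proves (2).

Finally let $j'>j$, and choose $n$ for which the conditions above hold for both $j$ and $j'$. The set $f_n(A_j\sm A_{j'})\cap N'$ lies in $N$ and is clopen in $M\sm\{f_nx\}$, so it is empty. Thus $A_j$ and $A_{j'}$ agree near $x$. As $j'$ was arbitrary, $e$ is the only end at $x$ that passes through $A_j$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~A]
Since $M$ has no cut pair, Proposition~\ref{degen} gives the convergence property, and local compactness follows. The local cut points form a countable invariant set. They are dense, since the finite frontier of a small open set contains a minimal separating set. The identity component of $\Homeo(M)$ has connected orbits, so it fixes every local cut point and is trivial.
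\end{proof}

\section{Allowing parabolic cut pairs}\label{sec:pairs}

In this section we prove Theorem~B. We first establish the convergence property, and then use separating sets of least size to prove cocompactness. The use of such sets as canonical objects follows Cashen--Macura \cite{CM}.

\begin{setup}\label{parsetup}
The boundary $M=\partial(G,\P)$ is a regular curve without cut points, and both points of every cut pair are parabolic. We write $H=\Homeo(M)$, and $P_x$ for the stabilizer of $x$ in $G$. A \emph{pivot} is a point that belongs to a cut pair and has an isolated end. For a pivot $x$, let $N_x$ be the set of $y$ such that $\{x,y\}$ is a cut pair.
\end{setup}

Let $x$ be a pivot. By Lemma~\ref{ends}, the group $P_x$ has more than one end and has an isolated end. So $P_x$ is two-ended, and there are exactly two ends $e^-,e^+$ at $x$. For $y\in N_x$, the set $M\sm\{x,y\}$ therefore has two components $Q_y^-$ and $Q_y^+$, which are neighborhoods of $e^-$ and $e^+$.

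Write $y<z$ if $z\in Q_y^+$, or equivalently if $Q_y^-\cup\{y\}\subset Q_z^-$. This is a linear order on $N_x$. For $y<z$, the set $B(y,z)=Q_y^+\cap Q_z^-$ is nonempty and open, and its frontier lies in $\{y,z\}$. So any two points of $N_x\cup\{x\}$ form a cut pair. By Lemma~\ref{limits}(2), the set $N_x\cup\{x\}$ is closed.

\begin{lem}\label{pivot}
If $x$ is a pivot, then $N_x$ contains no pivot. Moreover, $N_x$ is discrete, is order isomorphic to $\Z$, and accumulates at both ends at $x$.
\end{lem}
\begin{proof}
Suppose $z\in N_x$ is a pivot. Then $N_x\cup\{x\}\subset N_z\cup\{z\}$, and equality holds by symmetry. This closed set is invariant under $P_x$ and $P_z$, which generate a non-elementary group. So it is uncountable, although it consists of parabolic points. This is a contradiction.

Next suppose $z\in N_x$ is an accumulation point of $N_x$. Reversing the order if needed, take $y_1<y_2<\dots<z$ converging to $z$, and put $B_i=B(y_i,z)$. Each component of $B_i$ accumulates at $y_i$ and at $z$, so it contains $y_{i+1}$. Thus $B_i$ is connected. By Lemma~\ref{limits}, the proper closed set $\bigcap_i\bar B_i$ has frontier contained in $\{z\}$, so it equals $\{z\}$. Each $B_i$ agrees with $Q_z^-$ near $z$. Hence $Q_z^-$ contains exactly one end at $z$. This makes $z$ a pivot, which is a contradiction.

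So $N_x$ is closed and discrete in $M\sm\{x\}$. Its order intervals lie in the compact sets $\bar{B(y,z)}$, so they are finite. An element of $P_x$ of infinite order that fixes $e^\pm$ preserves the order and fixes no point of $N_x$. Thus $N_x$ has no first or last element, and the remaining claims follow.
\end{proof}

\begin{prop}\label{parconv}
In Setup~\ref{parsetup}, the group $H$ has the convergence property.
\end{prop}
\begin{proof}
Otherwise take $f_n$, $x$, $e$, $u$, $v$ and $I$ from Proposition~\ref{degen}. Then $x$ is a pivot, and so is each $f_nx$. Two pivots never form a cut pair, so $f_nx=u$ for all $n\in I$.

For such $n$, the map $f_n\colon N_x\to N_u$ is a monotone bijection between copies of $\Z$. Either almost all of these bijections coincide, or $\lim f_nz=u$ for every $z\in N_x$. In both cases the point $\lim f_nz$ tends to $u$ as $z$ tends to $e$ within $N_x$. But this point lies in $R(z)$, so it tends to $v\neq u$.
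\end{proof}

\begin{prop}\label{cocompact}
In Setup~\ref{parsetup}, the group $H$ is totally disconnected and the image of $G$ is a uniform lattice in $H$.
\end{prop}
\begin{proof}
Let $k\geq2$ be the least size of a separating set, and let $\mathcal C$ be the family of separating sets of size $k$, with the Hausdorff metric. It is countable, by hypothesis if $k=2$ and by Whyburn's theorem if $k\ge3$. By Lemma~\ref{limits}(2), its members of diameter at least $\delta$ form a compact set for each $\delta>0$.

The Cantor--Bendixson derivatives of $\mathcal C$ are closed and $H$--invariant. They are eventually empty, since $\mathcal C$ is countable and locally compact. By expansivity, every nonempty derivative meets one fixed compact set. So the first empty derivative does not occur at a limit ordinal, and there is a last nonempty derivative $\mathcal D$. It is closed and discrete, so by expansivity it consists of finitely many $G$--orbits.

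The pointwise stabilizer $H_S$ of any $S\in\mathcal D$ is open, because $\mathcal D$ is discrete. The members of $\mathcal D$ have dense union, so $H$ is totally disconnected.

We claim that $H_S$ is compact. If not, it contains a collapsing sequence $(h_n)$. This forces $k=2$ and $S=\{r,a\}$, where $r$ is repelling and $a$ is attracting. The point $r$ is parabolic, so some $q\in P_r$ moves $a$. The sets $h_nqS=\{r,h_nqa\}$ belong to $\mathcal D$, differ from $S$, and converge to $S$. This contradicts discreteness.

The $H$--orbit of $S$ is a finite union of $G$--orbits, so $H$ is a finite union of double cosets $GhH_S$. The image of $G$ is discrete because its action is a convergence action.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Propositions~\ref{parconv} and~\ref{cocompact} show that (1) implies (2), and clearly (2) implies (3).

Suppose (1) fails. It suffices to find a proper closed set $K$ such that the closed subgroup of homeomorphisms supported in $K$ is not compact. Indeed $K$ has arbitrarily small translates, so every neighborhood of the identity then contains a conjugate of this subgroup.

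First let $x$ be a cut point. It is parabolic by \cite{DH}. Choose distinct components $U$ and $U'$ of $M\sm\{x\}$. If infinitely many elements of $P_x$ preserve $U$, restrict them to $U$ and extend by the identity. Otherwise there are infinitely many components $qU\ne U,U'$ with $q\in P_x$. For each, exchange $U$ and $qU$ by $q$ and $q^{-1}$, and fix everything else. In both cases we get homeomorphisms supported in $M\sm U'$ that converge to $x$ on $U$.

If there is no cut point, some cut pair contains a conical point. Lemma~\ref{ends} gives a loxodromic $h$ such that $\{h^\pm\}$ is a cut pair. By \eqref{bound} its complement has finitely many components, so some power of $h$ preserves a component $U$. Restrict this power to $U$, extend by the identity, and iterate.
\end{proof}

\begin{cor}\label{lattices}
In Setup~\ref{parsetup}, a finitely generated group has $M$ as a Bowditch boundary if and only if it maps with finite kernel onto a uniform lattice in $H$. All these groups act properly and cocompactly on one locally finite connected graph.
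\end{cor}
\begin{proof}
Condition (3) of Theorem~B depends only on $M$, so (2) holds for every group with boundary $M$. Conversely, a uniform lattice has a convergence action on $M$. Since $H$ is the product of the lattice and a compact set, this action is expansive and has limit set $M$. Now apply Theorem~\ref{gy}. For the last claim, take a Cayley--Abels graph \cite{KM} of the compactly generated group $H$.
\end{proof}

\section{Pinching boundaries of trees}\label{sec:pinch}

In this section we give a criterion for a quotient of $Z(T)$ to be a Bowditch boundary, and we use it to prove Theorem~C. For free groups and cyclic subgroups, these quotients are the decomposition spaces of Otal \cite{Ot} and Cashen--Macura \cite{CM}.

\begin{defn}
Let $T$ be a $G$--tree and let $Z=Z(T)$. An edge \emph{splits} a subset of $Z$ if the subset meets both of its halves. A \emph{pattern} is a $G$--invariant partition of $Z$ into at least three closed \emph{classes}, such that each edge splits only finitely many classes.
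\end{defn}

\begin{prop}\label{pattern}
The quotient $M$ of $Z$ by a pattern is a Bowditch boundary of $G$, and it has a basis of open sets with finite frontiers. Its parabolic points are the classes that have more than one point or consist of a vertex.
\end{prop}
\begin{proof}
Let $\pi\colon Z\to M$ be the quotient map. A clopen set $A$ is a finite Boolean combination of halves, so $\pi(A)\cap\pi(Z\sm A)$ is finite. It follows that the classes form a null family, so $M$ is compact and metrizable. It also follows that the open sets $M\sm\pi(Z\sm A)$, which form a basis, have finite frontiers. The action on $M$ is a minimal non-elementary convergence action.

Let $X$ be a class with more than one point, and let $P$ be its stabilizer. Any collapsing sequence in $P$ has its attracting and repelling points in $X$. So $P$ acts properly discontinuously on $Z\sm X$. We show that this action is cocompact.

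The edges that split $X$ form a subtree $T_X$. There are finitely many $G$--orbits of pairs consisting of an edge and a class that it splits, so $T_X/P$ is finite. Every end of $T_X$ lies in $X$, because $X$ is closed. So $Z\sm X$ is the union of the sets $D_v$ of points whose nearest vertex in $T_X$ is $v$. If $v\in X$, then $G_v\le P$, and $D_v$ is a union of finitely many $G_v$--orbits of halves. If $v\notin X$, then $v$ has finite valence in $T_X$, again because $X$ is closed, and $D_v$ is compact. This proves cocompactness. As $M$ is perfect, $\pi(X)$ is parabolic.

Now suppose the action on $M$ is not expansive. Then there are $z_n,z_n'$ in distinct classes with
\[\sup_{g\in G}d(\pi gz_n,\pi gz_n')\longrightarrow0.\]
After translating and passing to a subsequence, a fixed edge $e$ separates $z_n$ from $z_n'$, and both sequences converge. Their limits are distinct points of one class $X$, with stabilizer $P$. We may assume that $z_n\notin X$ for all $n$.

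By cocompactness, after passing to a subsequence there are $p_n\in P$ such that $p_nz_n$ converges to a point outside $X$. Then $p_nz_n'$ stays away from $X$ as well. The $p_n$ leave every finite set, so we may assume that they collapse. One half of $e$ misses the repelling point, and its images shrink to the attracting point, which is in $X$. This half contains either all $z_n$ or all $z_n'$, a contradiction. So Theorem~\ref{gy} applies.

A class consisting of a vertex is parabolic in $Z$, and hence in $M$. The stabilizer of an end of $T$ is finite or contains a hyperbolic isometry, since edge stabilizers have bounded order. Such an isometry fixes a second end, so a class consisting of an end is not parabolic.
\end{proof}

\begin{exmp}\label{vfree}
Let $G$ be virtually free, and suppose $\partial(G,\P)$ is a nondegenerate continuum. It is obtained from $\partial G$ by collapsing the limit sets of the peripheral subgroups \cite{Tr}. These subgroups are finitely generated and lie in finitely many conjugacy classes, so their limit sets define a pattern. Thus $\partial(G,\P)$ is a regular curve. This includes the Hruska--Walsh boundary of $\Z/3*\Z/3*\Z/3$, which has parabolic cut pairs \cite{HW,Sr}.
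\end{exmp}

\begin{proof}[Proof of Theorem~C]
By Theorem~A, the action of $G$ is a convergence action. Let $\mathcal B$ be the Boolean algebra of subsets of $M$ whose frontier is a finite set of local cut points. It contains a basis: if an open set has finite frontier, then the interior of its closure lies in $\mathcal B$.

Let $S$ be a finite set of local cut points, and let $E$ be a finite set containing no local cut point. We claim that \emph{for all but finitely many $g$, some component of $M\sm S$ contains all but at most one point of $gE$}. It suffices to check this along a collapsing sequence $(g_n)$, with repelling point $r$. Since $M\sm\{r\}$ has no cut point, any two points $a,b\in E\sm\{r\}$ lie on a simple closed curve $J\subset M\sm\{r\}$. For large $n$, the curve $g_nJ$ is so small that it contains at most one point of $S$. Then $g_nJ\sm S$ is a connected set containing $g_na$ and $g_nb$. This proves the claim.

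Choose a set $\tau$ of three points that are not local cut points. For $A\in\mathcal B$ put
\[\widehat A=\{g\in G: |g\tau\cap A|\ge2\}.\]
Apply the claim to $E=\tau\cup s\tau$ for each generator $s$. It shows that only finitely many edges of the Cayley graph leave $\widehat A$. So $\widehat A$ determines a clopen set of ends of $G$. By the claim again, this assignment is an equivariant homomorphism of Boolean algebras.

Let $Z$ be the quotient of the space of ends in which two ends are identified when none of these clopen sets separates them. Each $z\in Z$ determines an ultrafilter on $\mathcal B$, and the closures of its members have a single common point $\pi(z)$. The map $\pi\colon Z\to M$ is continuous and equivariant. Every clopen subset $Z_A$ of $Z$ comes from some $A\in\mathcal B$, and
\begin{equation}\label{finite}
\pi(Z_A)\cap\pi(Z\sm Z_A)\subset\Fr A.
\end{equation}

Since $G$ has no finite orbit in $M$, the space $Z$ is infinite. So $G$ has infinitely many ends. Its action on its ends is then a minimal convergence action, and the same holds for its action on $Z$. Thus $Z$ is a Cantor set and $\pi(Z)$ is the limit set.

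If $G$ is finitely presented, Theorem~\ref{cantor} identifies $Z$ with some $Z(T)$. By \eqref{finite}, the fibers of $\pi$ form a pattern. Proposition~\ref{pattern} completes the proof.
\end{proof}

\section{Realizing groups as homeomorphism groups}\label{sec:realize}

In this section we prove Theorem~D. We first pinch the limit set of a free subgroup to get a $3$--connected curve $M_0$. We then pinch finitely many orbits of loxodromic pairs, chosen so that only elements of $G$ preserve their union.

\begin{setup}
Let $G$ be finitely generated, with infinitely many ends and no nontrivial finite normal subgroup. Stallings' theorem provides a $G$--tree $T$. A two-ended group acts on a line with finite stabilizers, so after refining $T$ we may assume that no vertex stabilizer is two-ended. Put $Z=Z(T)$, and fix halves $B_1,\dots,B_9$ coming from pairwise disjoint half-trees.
\end{setup}

The first lemma is a version of the Whitehead graph arguments in \cite{Ot,CM}.

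\begin{lem}\label{connected}
There is a finite list of pairs $(U,V)$ of nonempty open subsets of $Z$ such that the quotient by a pattern is a $3$--connected regular curve whenever the following hold.
\begin{enumerate}
\item No class meets five of the $B_i$.
\item For each pair $(U,V)$ in the list, some class meets both $U$ and $V$.
\end{enumerate}
\end{lem}
\begin{proof}
For each vertex $v$, choose a connected $G_v$--invariant graph whose vertices are the edges at $v$, with finitely many orbits of edges. Do this equivariantly in $v$. Joining also the vertices at distance two gives a graph $W_v$ that stays connected when any one vertex is deleted. Each edge of $W_v$ determines two halves, both pointing away from $v$. Put one such pair from each of the finitely many $G$--orbits in the list. Add all pairs $(B_i,sB_j)$, where $s$ runs through a finite generating set containing $1$.

Let $X$ be a union of at most two classes. Let $\phi\colon Z\sm X\to\{0,1\}$ be locally constant, and constant on classes. We must show that $\phi$ is constant.

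First, $\phi$ is constant on every half that misses $X$. If not, pass to successively smaller halves on which it is not constant. This process stops, since the halves along a ray form a neighborhood basis of its end. We reach a half, rooted at a vertex $v$, on which $\phi$ is not constant although it is constant on each subhalf beyond an edge at $v$. By (2) and the choice of $W_v$, these constants agree. If $v\in Z$, then $\phi(v)$ has the same value by continuity. This is a contradiction.

By (1), for each $g\in G$ some $gB_i$ misses $X$. If $gB_i$ and $gsB_j$ both miss $X$, then $\phi$ has the same value on them by (2). So $\phi$ takes one value on all the sets $gB_i$ that miss $X$. Every nonempty open subset of $Z\sm X$ contains such a set, so $\phi$ is constant.
\end{proof}

The next construction is a standard small cancellation device; compare the free subgroups built in \cite{DGO}.

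\begin{lem}\label{free}
There is a free subgroup $F<G$ of rank two, acting freely on $T$, whose limit set $\Lambda\subset Z$ satisfies $g\Lambda\cap\Lambda=\emptyset$ for $g\notin F$. The translates of $\Lambda$, together with the remaining singletons, form a pattern that satisfies both conditions of Lemma~\ref{connected}.
\end{lem}
\begin{proof}
Some segment of $T$ has trivial pointwise stabilizer. To see this, choose a segment whose pointwise stabilizer $K$ has least order. Then $K$ fixes every longer segment containing it, and so it fixes a half-tree. The translates of this half-tree by the powers of a suitable hyperbolic element exhaust $T$. The corresponding conjugates of $K$ all fix a common edge, so there are finitely many of them. One of them therefore fixes $T$. The kernel of the action is finite and normal, so $K=1$.

For each pair $(U,V)$ in the list, choose a segment such that every line containing it has one end in $U$ and the other in $V$. Any proper closed subset of $Z$ can be moved into any half. So by induction, one segment contains translates of all these segments, and of a segment with trivial stabilizer. Fix a hyperbolic element $a$, with axis $A$ and translation length $\ell$. Moving $A$ beyond each end of the long segment, we find $t\in G$ such that the bridge from $A$ to $tA$ contains a translate of that segment.

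Choose $s_1,\dots,s_4$ so that the lines $s_iA$ are distinct. For large $N$, let $F$ be generated by
\[\alpha=s_1a^Nta^{2N}ta^{3N}s_2^{-1},\qquad \beta=s_3a^{4N}ta^{5N}ta^{6N}s_4^{-1}.\]
Below, $O(1)$ denotes a quantity bounded independently of $N$. Distinct translates of $A$ overlap in length $O(1)$. Indeed, up to the action of $\langle a\rangle$ only finitely many share an edge with $A$, and none of them shares a ray with $A$.

Expand a reduced bi-infinite word in $\alpha$ and $\beta$. Each factor $a^{\pm kN}$ gives a segment of length $kN\ell$ in a translate of $A$. We call the segment a \emph{run of type $k$}, and the translate its \emph{carrier}. Consecutive runs have distinct carriers, and their adjacent endpoints are $O(1)$ apart. So for large $N$ the runs, each shortened by $O(1)$, lie in order along a line of $T$ with gaps of length $O(1)$. The carrier of a run of type $k$ meets this line in length $kN\ell+O(1)$. Every other translate of $A$ meets it in length $O(1)$.

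It follows that $F$ is free on $\alpha$ and $\beta$, and that its nontrivial elements have translation length at least $N\ell$. These lines and their $F$--translates make up the minimal subtree $T_F$, and their ends make up $\Lambda$.

Suppose $g\Lambda$ meets $\Lambda$. Then $g$ carries a ray of one such line into another such line. Far along the ray it takes carriers to carriers, preserving type and adjacency. After multiplying $g$ on both sides by elements of $F$, it therefore preserves each of $s_1A$ and $s_1a^NtA$, or each of $s_3A$ and $s_3a^{4N}tA$. So it fixes the bridge between them, and is trivial. Hence the original $g$ lies in $F$.

Since $T_F/F$ is finite, each edge lies in finitely many translates of $T_F$. So we have a pattern. Condition (2) holds because $T_F$ contains a translate of the bridge.

If a translate of $\Lambda$ meets five of the $B_i$, then $T_F$ contains a subtree of diameter $O(1)$ with five leaves. For large $N$ this subtree embeds in $T_F/F$. The sum of $(\text{valence}-2)$ over its interior vertices is $3$. But $T_F/F$ has rank two and no leaves, so the sum over all its vertices is $2$. This contradiction proves condition (1).
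\end{proof}

Let $M_0$ be the quotient by this pattern, and let $H=\Homeo(M_0)$. By Theorem~B, the group $H$ is locally compact and totally disconnected, and $G$ is a uniform lattice in it. Let $p\in M_0$ be the image of $\Lambda$. It is parabolic, with stabilizer $F$. For $s\in G\sm F$, let $O_s$ be the $G$--orbit of the unordered pair $\{p,sp\}$.

\begin{lem}\label{normal}
Suppose a group has a minimal non-elementary convergence action on a space $M$, and normalizes a relatively compact subgroup $K$ of $\Homeo(M)$. Then $K$ is trivial.
\end{lem}
\begin{proof}
Let $k\in K$ and let $g$ be loxodromic. Along a subsequence, $k_n=g^{-n}kg^n$ converges to some $k_\infty$. Choose $z\neq g^-$ with $k_\infty z\ne g^-$. Passing to the limit in $kg^nz=g^nk_nz$ gives $kg^+=g^+$. Such points are dense.
\end{proof}

\begin{lem}\label{isolated}
There is a compact set $C\subset H\sm G$ that meets every subgroup of $H$ properly containing $G$.
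\end{lem}
\begin{proof}
By van Dantzig's theorem there is a compact open subgroup $U$ with $U\cap G=1$. Choose an open subgroup $V\le U$ such that $sVs^{-1}\subset U$ for all $s$ in a finite symmetric generating set of $G$. Choose a compact set $K$ with $H=GK$, and put
\[C=(K\sm GU)\cup(U\sm V).\]
Suppose a subgroup $\Gamma\ge G$ misses $C$. Then $\Gamma=G(\Gamma\cap U)$ and $\Gamma\cap U=\Gamma\cap V$. The second equality shows that $G$ normalizes $\Gamma\cap U$. So $\Gamma\cap U$ is trivial by Lemma~\ref{normal}, and $\Gamma=G$.
\end{proof}

\begin{lem}\label{orbits}
If $h\in H$ preserves every $O_s$, then $h\in G$.
\end{lem}
\begin{proof}
The map $h$ preserves $Gp$, so we may assume $hp=p$. Then for each $s\notin F$, the point $h(sp)$ lies in $Fsp$ or in $Fs^{-1}p$.

Let $z\ne p$, and choose $w\neq p$ outside the orbit $Fh(z)$. Taking high powers of loxodromic elements, we find $s_n$ with $s_np\to z$ and $s_n^{-1}p\to w$. The group $F$ acts freely and properly discontinuously on $M_0\sm\{p\}$. So if $h(s_np)\in Fs_n^{-1}p$ for infinitely many $n$, then $h(z)\in Fw$, which is false. Hence $h(s_np)\in Fs_np$ for large $n$, and $h(z)\in Fz$.

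Thus $h$ is a deck transformation for the quotient of the connected space $M_0\sm\{p\}$ by $F$. So $h\in F$.
\end{proof}

We now approximate $O_s$ by orbits of loxodromic pairs, in the way that closed geodesics winding into a cusp approximate a geodesic from the cusp to itself. Let $\Theta$ be the locally compact space of unordered pairs of distinct points of $M_0$. Write $[L]$ for the counting measure of $L\subset\Theta$. Convergence of measures is tested against compactly supported continuous functions.

\begin{lem}\label{approx}
For each $s\notin F$, there are an integer $c\geq1$ and elements $g_n\in G$, loxodromic on $M_0$, such that $[G\{g_n^\pm\}]\to c\,[O_s]$.
\end{lem}
\begin{proof}
Choose $b\in F\sm\{1\}$ and a vertex $o$ on its axis. Put $g_n=b^ns$. In $Z$ we have $sb^+\ne b^-$, since $s\Lambda$ misses $\Lambda$. So for large $n$ the element $g_n$ is loxodromic, and its fixed points converge to $b^+$ and $s^{-1}b^-$. Likewise, the fixed points of $b^isb^j$ converge to $b^+$ and $b^-$ as $i,j\to\infty$. In $M_0$ we get $\{g_n^\pm\}\to\{p,s^{-1}p\}\in O_s$.

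Suppose that, for infinitely many $n$, we are given translates $\gamma_n\{g_n^\pm\}$ whose diameters in $M_0$ are bounded below. We claim that a subsequence of $(\gamma_n)$ becomes constant after right multiplication by powers of $g_n$.

Pass to a subsequence along which these pairs converge in $Z$. Then the translated axes eventually contain a common edge $e$. The axis of $g_n$ is covered by the $\langle g_n\rangle$--translates of $[s^{-1}o,o]\cup[o,b^no]$. So we may assume that $\gamma_n^{-1}e=b^{j_n}e'$, where $0\le j_n\le n$ and $e'$ is a fixed edge. Edge stabilizers are finite, so we may also assume that $\gamma=\gamma_nb^{j_n}$ is constant.

If $j_n$ has a bounded subsequence, the claim follows. It also follows if $n-j_n$ has one, because $\gamma_ng_n=\gamma b^{n-j_n}s$. Otherwise, note that $\gamma_n\{g_n^\pm\}$ is the $\gamma$--translate of the fixed pair of $b^{n-j_n}sb^{j_n}$. It converges to $\gamma\{b^\pm\}$, which is a single point of $M_0$. This contradiction proves the claim.

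So for each $\delta>0$ there is a finite set $S\subset G$ such that, for large $n$, every translate of $\{g_n^\pm\}$ of diameter at least $\delta$ lies in $S\{g_n^\pm\}$. A subsequence of the counting measures therefore converges to a nonzero integer-valued measure concentrated on $O_s$. The limit is $G$--invariant, so it is a multiple of $[O_s]$.
\end{proof}

\begin{prop}\label{asym}
There is a finite union $L\subset\Theta$ of $G$--orbits of loxodromic fixed pairs whose stabilizer in $H$ is $G$.
\end{prop}
\begin{proof}
By Lemma~\ref{approx}, each $O_s$ is closed and discrete in $\Theta$, so its stabilizer is closed in $H$. Let $C$ be as in Lemma~\ref{isolated}. By Lemma~\ref{orbits} and compactness, there are distinct orbits $O_{s_1},\dots,O_{s_m}$ such that no element of $C$ preserves each of them.

Apply Lemma~\ref{approx} to each $s_i$, obtaining an integer $c_i$ and a sequence of orbits. An orbit occurs only finitely often in this sequence, since the limit is concentrated on parabolic pairs. Choose positive integers $k_i$ such that the products $k_ic_i$ are distinct. Let $L_n$ be the union, over all $i$, of $k_i$ distinct orbits taken from the $i$th sequence beyond its $n$th term. For large $n$, the orbits chosen for different $i$ are distinct, because their limits differ. Hence
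\[[L_n]\longrightarrow\mu=\sum_{i=1}^m k_ic_i\,[O_{s_i}].\]

Suppose that no $L_n$ has stabilizer $G$. Then each $L_n$ is preserved by some $h_n\in C$. A subsequence converges to some $h\in C$, which preserves $\mu$. Since the masses $k_ic_i$ are distinct, $h$ preserves each $O_{s_i}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~D]
Clearly (2) implies (3). If (3) holds, then $G$ is a countable locally compact group by Theorem~A, so it is discrete. Theorem~C and Lemma~\ref{normal} then give (1).

Assume (1), and take $L$ from Proposition~\ref{asym}. Its pairs are pairwise disjoint and contain no parabolic point of $M_0$, so we may regard them as pairs of ends of $T$. Each edge lies on finitely many of the corresponding axes. Adding these pairs as classes to the pattern of Lemma~\ref{free} therefore gives a pattern, which still satisfies the conditions of Lemma~\ref{connected}. Its quotient $M$ is a $3$--connected regular curve and a Bowditch boundary of $G$. The action is faithful, since its kernel is finite and normal. Let $q\colon M_0\to M$ be the map that pinches the pairs of $L$.

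We first recognize the pinched points topologically. By Lemma~\ref{ends}, a conical point of $M$ has one end, and a parabolic point has as many ends as its stabilizer. By Proposition~\ref{pattern}, that stabilizer is a conjugate of $F$, a vertex stabilizer of $T$, or the stabilizer of a pair in $L$. Exactly the last kind are two-ended. So every $f\in\Homeo(M)$ permutes the images of the pairs of $L$.

Let $\{z,z'\}\in L$ have image $x$. Since $L$ is a null family, $z$ and $z'$ have disjoint open neighborhoods $U$ and $U'$ such that no other pair of $L$ meets both. Then $q(U)$ and $q(U')$ divide a small punctured neighborhood of $x$ into two open sets, each accumulating at $x$. These are neighborhoods of the two ends at $x$. Thus the ends at $x$ correspond to $z$ and $z'$, and a sequence in $M_0\sm\{z,z'\}$ converges to $z$ exactly when its image tends to the corresponding end.

Lift $f$ to a bijection $\tilde f$ of $M_0$, using its action on ends at the pinched points. The previous paragraph shows that $\tilde f$ is continuous at the points of pairs in $L$. At the other points the fibers of $q$ are singletons, and continuity follows from compactness. So $\tilde f\in H$, and it preserves $L$. Hence $\tilde f\in G$, and $f$ is induced by an element of $G$. This proves (2).
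\end{proof}

\begin{proof}[Proof of Corollary~E]
There are continuum many finitely generated groups $Q$ up to isomorphism, and a countable group has only countably many finitely generated subgroups. So the groups $Q*\Z$, with $Q\ne1$, fall into continuum many isomorphism classes. By Theorem~D, each is the homeomorphism group of a Bowditch boundary that is a $3$--connected regular curve. Regular curves are one-dimensional, and spaces with non-isomorphic homeomorphism groups are not homeomorphic.
\end{proof}

\end{document}
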